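\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{con}{Construction}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\g}{\mathcal{G}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SU}{\mathsf{SU}(2)}
\newcommand{\id}{\mathsf{id}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\ess}{\mathsf{ess}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}

\title{Optimal expansion by typical smooth maps}
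\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that almost every tuple of diffeomorphisms of a closed manifold has the
optimal restricted spectral gap: modulo compact operators, it acts on $L^2$
exactly as the free group acts on its Cayley tree. It follows that two random
smooth maps of the circle, close to rotations, define a continuous monotone
expander. The proof uses neither arithmetic nor a product theorem.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

A finite family $\Psi$ of maps of a probability space is a {\em continuous
expander} if, for some $c_0>0$,
$$\Big|\bigcup_{\psi\in\Psi}\psi(A)\Big|\ge(1+c_0)|A|
\quad\text{whenever } |A|\le 1/2 .$$
Bourgain and Yehudayoff \cite{BY} built such a family from monotone maps of the
interval. This gave monotone expander graphs of bounded degree, and dimension
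expanders over all fields. Their maps are M\"obius transformations with rational
coefficients. The core of their proof is a {\em restricted spectral gap}, a bound
on the averaging operator at high frequencies, which rests on a product theorem in
$\SL_2(\R)$.

Ordinary graphs need no such care. A random regular graph expands, and by
Friedman's theorem \cite{Fr} its spectral gap is asymptotically the best possible.
The lack of a probabilistic argument for monotone maps is pointed out in
\cite{DW,BY}, and again in \cite{Dv}. We give such an argument, with the optimal
constant, on the circle and on every other closed manifold.

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$ and volume
one. Fix $k\ge2$ and $r\in\{2,3,\ldots,\infty\}$. Let $\D$ be the group of all
$C^r$ diffeomorphisms of $M$ or, if $d\ge2$, the subgroup preserving the volume or
a given symplectic form. A property holds for {\em almost every} tuple in $\D^k$
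if the set $N$ where it fails is Haar null in the sense of Christensen \cite{Ch}:
some Borel probability measure on $\D^k$ vanishes on all two-sided translates of
$N$. This is the usual substitute for Haar measure zero in infinite dimension. It
implies that the property holds on a dense set.

A tuple $(f_1,\ldots,f_k)$ defines an action of the free group $F$ of rank $k$.
Writing $J_w$ for the absolute value of the Jacobian of $w\in F$, we get a unitary
representation on $L^2(M)$,
$$U_wg=(g\circ w^{-1})\,J_{w^{-1}}^{1/2}.$$
Let $\lambda$ be the regular representation of $F$ on $\ell^2(F)$, and let
$\norm{\cdot}_{\ess}$ be the distance to the compact operators.

\setcounter{theorem}{-1}
\begin{theorem}\label{thm:main}
For almost every tuple in $\D^k$, and every finitely supported
$b:F\to\mathbb{C}$,
$$\Big\|\sum_w b(w)U_w\Big\|_{\ess}=\Big\|\sum_w b(w)\lambda_w\Big\| .$$
In particular, the essential spectrum of
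$T=\frac1{2k}\sum_s(U_{f_s}+U_{f_s}^{-1})$ is $[-\rho_k,\rho_k]$, where
$\rho_k=\sqrt{2k-1}/k$.
\end{theorem}

The first statement says that the $U_w$ generate the reduced $C^*$-algebra of $F$
modulo compact operators. The second then follows from Kesten's description of the
spectrum of the tree \cite{Ke}.

No tuple does better. For a unit vector $g\ge0$, the number $\ip{T^{2n}g}{g}$ is
at least the return probability of the $2n$-step walk on $F$. Shrinking the support
of $g$ shows that $\norm{T}_{\ess}\ge\rho_k$ always. Finitely many eigenvalues may
lie outside a given neighborhood of $[-\rho_k,\rho_k]$, and they do when the maps
are close to the identity.

On the circle, the theorem is the restricted spectral gap in its sharp form: for
each $\eta>0$ and every fine enough partition into equal arcs,
$\norm{Tg}\le(\rho_k+\eta)\norm{g}$ for all $g$ with mean zero on each arc. Here
$k=2$ is allowed.

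The second theorem passes from high frequencies to all sets. It applies to all
pairs of words at once, not only to the generators.

\begin{theorem}\label{thm:exp}
Almost every tuple in $\D^k$ has the following property. If $u,v\in F$ do not
commute and $4/5\le J_u,J_v\le5/4$ everywhere, then there is $c>0$ with
\begin{equation}\label{eq:poincare}
\norm{g\circ u-g}+\norm{g\circ v-g}\ge c\,\Big\|g-\int g\Big\|
\qquad\text{for all } g\in L^2(M),
\end{equation}
and $\{\id,u,u^{-1},v,v^{-1}\}$ is a continuous expander.
\end{theorem}

On the circle, take $u=f_1$ and $v=f_2$ orientation preserving, with derivatives
between $4/5$ and $5/4$. Cutting the circle breaks each map into at most two
increasing pieces. The discretization of \cite{BY} then gives monotone expander
graphs of bounded degree, now by the probabilistic method. In the volume preserving
case the condition on Jacobians is automatic, so {\em every} non-abelian subgroup
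of a typical group acts with a spectral gap.

Spectral gaps in Lie groups are known for generators with algebraic entries, by
Bourgain and Gamburd \cite{BG} for $\SU$ and by Boutonnet, Ioana and Salehi
Golsefidy \cite{BIS} for simple groups in general. These proofs do not give the
optimal constant. That constant is attained by the arithmetic rotations of
Lubotzky, Phillips and Sarnak \cite{LPS}. The graphs of \cite{BY} were amplified to
almost Ramanujan graphs in \cite{JMRW}, with a number of monotone maps polynomial
in the degree.

For volume preserving maps, DeWitt and Dolgopyat \cite{DD} proved an essential
spectral gap under a hypothesis called coexpansion on average. Hypotheses of this
kind were conjectured in \cite{DK,DD} to be generic. That approach does not
determine the essential spectrum, and it does not apply to the circle. We do not
use it. The closest relatives of Theorem~\ref{thm:main} are the strong convergence
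theorems for random matrices \cite{HT} and random permutations \cite{BC}, where the
amount of randomness grows with the dimension.

We do not settle the analogous problem inside a Lie group. Whether almost every pair
in $\SU$ has a spectral gap \cite{GJS,PS} is left open, and so is the corresponding
question for M\"obius maps. Our proof needs independent perturbations at many
places, and a Lie group has too few parameters for that.

The proof goes as follows.

{\em The random maps.} At each of a sequence of rapidly decreasing scales, cover
$M$ by small cells and translate each cell by a tiny independent random vector. A
range of frequencies is handled by one scale, at which the translations are much
longer than the wavelength.

{\em Bounding the norm.} We prove a version of Haagerup's inequality \cite{Ha},
valid at high frequencies, for words of controlled length. There are three steps.

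{\em (i) Few cycles.} No point is nearly fixed by two short non-commuting words.
This takes the place of the diophantine property in \cite{BG,BY}. The idea that a
random lift of a graph with few short cycles has a small new spectrum is due to
Bilu and Linial \cite{BL} and to Mohanty, O'Donnell and Paredes \cite{MOP}.
Estimating the probability of near-periodicity by perturbing along an orbit is in
the spirit of Kaloshin and Hunt \cite{KH}.

{\em (ii) Decoupling.} Mark one letter in each word, and activate a sparse random
set of cells. As in the selection arguments of Bourgain and Tzafriri \cite{BT}, it
is enough to treat paths that meet an active cell only at the marked letter. The
operator becomes a sum of independent terms, with negligible mean.

{\em (iii) Recursion.} The matrix Khintchine inequality bounds this sum by two
variances. One is controlled by (i). The other is an operator of the same kind, with
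shorter words. Iterating gives the optimal exponent.

{\em From norms to sets.} It remains to exclude invariant functions. Such a function
is determined by its invariance outside one small cell. So it does not depend on the
random translation of that cell, and it must be constant there.

\section{A random expander}

\begin{notation}
The letter $C$ denotes constants that may depend on $M$, $\D$, $k$ and the fixed
maps $\alpha_s,\beta_s$ below. They do not depend on $j$ or on the random variables.
The same goes for the meaning of ``$j$ is large''. The ball of radius $x$ around $0$
in $\R^d$ is $B(x)$. Put
$$K_j=\exp(j^5),\qquad \ell_j=\exp(-2^{j^2}),\qquad a_j=\ell_j^{\,j}.$$
For large $j$, each of $1/K_j,\ \ell_j,\ a_j,\ \ell_{j+1}$ is smaller than any fixed
power of the one before it.
\end{notation}

\begin{con}
Fix smooth vector fields $X_1,\ldots,X_d$, supported in $B(4)$ and equal to the
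coordinate fields on $B(3)$. If $\D$ preserves the volume or a symplectic form, take
them divergence free or Hamiltonian, by cutting off linear stream functions or linear
Hamiltonians. For $|t|\le1$ let $\tau_t$ be the time-one map of $\sum t_iX_i$. Then
$\tau_t(x)=x+t$ on $B(2)$, and $\tau_t^{-1}=\tau_{-t}$.

Fix a finite atlas of relatively compact charts, volume preserving or Darboux when
relevant, and a large $j_0$. A {\em cell} $c$ of {\em level} $j\ge j_0$ is a chart
with a point $\zeta$ in it. Its {\em core} and {\em halo} are the images in $M$ of
$\zeta+B(\ell_j)$ and $\zeta+B(5\ell_j)$. Choose at most $C\ell_j^{-d}$ cells whose
cores cover $M$. Give them at most $C$ {\em colors}, so that cells of one color have
disjoint halos. For instance, take the centers from a lattice of mesh $\ell_j/d$,
and color by chart and residue class.

For each cell, pick independently a vector $t_c$ so that $t_c/a_j$ has a fixed smooth
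even density on $B(1)$. Let $\tau_c$ be the diffeomorphism of $M$ given in the chart by
$$x\mapsto\zeta+\ell_j\,\tau_{t_c/\ell_j}\big((x-\zeta)/\ell_j\big),$$
and by the identity elsewhere. It is supported in $\zeta+B(4\ell_j)$ and translates
$\zeta+B(2\ell_j)$ by $t_c$. Let $\phi_j$ be the composition, color by color, of the
maps $\tau_c$ of level $j$. Finally, let
$$\phi=\phi_{j_0}\circ\phi_{j_0+1}\circ\phi_{j_0+2}\circ\cdots .$$
\end{con}

For every $q$, the $C^q$ distance from $\phi_j$ to the identity is at most
$C_qa_j\ell_j^{-q}$, which is summable in $j$. So the composition converges to a
smooth element of $\D$. All partial compositions, and their inverses, are bounded in
$C^2$.

Take $k$ independent copies $\phi^{(1)},\ldots,\phi^{(k)}$ of $\phi$. Each has its own
cells, and we say that the cells of $\phi^{(s)}$ have {\em label} $s$. The law of this
tuple is the measure that witnesses ``almost every''. So fix arbitrary
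$\alpha_s,\beta_s\in\D$, and put
$$f_s=\alpha_s\circ\phi^{(s)}\circ\beta_s .$$
We must show that the conclusions of both theorems hold almost surely. (The
exceptional sets are Borel, since $U_w$ is strongly continuous in the tuple.)

A {\em string} is a finite sequence of letters $f_s^{\pm1}$, applied from right to
left. Elements of $F$ are identified with reduced strings. The {\em path} of a string
from a point is the sequence of points it visits. A step from $y$ to $f_s(y)$, or from
$f_s(y)$ to $y$, has label $s$ and {\em site} $\beta_s(y)$. It {\em touches} a cell if
the labels agree and the site lies in the halo.

When a level $j$ is under discussion, a {\em reference path} is a path for the maps
obtained by setting $t_c=0$ in all cells of level $j$. A cell $c$ of level $j$
{\em steers} the pair $(w,x)$ if exactly one step of the reference path of $w$ from $x$
touches $c$, and the site of that step lies in the core of $c$. This does not depend
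on the variables of level $j$.

\begin{lemma}\label{lem:local}
Let $j$ be large, $w$ a string of length at most $100j^4$, $c$ a cell of level $j$, and
$x\in M$. For all values of the variables, and all $y$ within $\ell_j^2$ of $x$:
\begin{enumerate}
\item The path of $w$ from $y$ stays within $\ell_j^{3/2}$ of the reference path of $w$
from $x$.
\item If this reference path does not touch $c$, then $w(y)$ does not depend on $t_c$.
\item If $c$ steers $(w,x)$, then $w(y)=G(H(y)\pm t_c)$. Here $H$ and $G$ are embeddings,
into $\R^d$ and into $M$, that do not depend on $t_c$. They and their inverses have $C^2$
norm at most $K_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Strings of this length have $C^2$ norm at most $C^{j^4}\le K_j$, and level $j$ changes
each letter by at most $Ca_j$. This gives the first item. If $c$ has label $s$, write
\begin{equation}\label{eq:AB}
f_s=A\circ\tau_c\circ B,
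\end{equation}
where $A,B$ do not depend on $t_c$. Finer levels act first, so $B$ is within $Ca_j$ of
$\beta_s$. Hence $\tau_c$ acts trivially in a step whose reference step does not touch
$c$. It acts as a translation in a step whose reference site is in the core. The other
two items follow.
\end{proof}

Two statements carry the proof. The first, proved in Section~\ref{sec:cycles}, says that
orbits contain few short cycles. Let $\g_j$ be the following event, which does not depend
on the variables of level $j$:
\begin{quote}
For all values of the variables of level $j$, and all $x\in M$, any two elements of $F$
of length at most $10j^3$ that move $x$ by at most $\ell_j^{3/4}$ commute.
\end{quote}

\begin{lemma}\label{lem:cycles}
Almost surely, $\g_j$ holds for all large $j$.
\end{lemma}

The second, proved in Section~\ref{sec:gap}, is the restricted spectral gap. Fix nested
finite Borel partitions $\p_j$ of $M$, with at most $\ell_j^{-2d}$ pieces, each of diameter
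at most $\ell_j$. Common refinements of Voronoi partitions will do. Let $\Pi_j$ be the
orthogonal projection onto $\p_j$-measurable functions, and let
$$\Delta_j=\Pi_{j+2}-\Pi_{j+1}.$$
A {\em system} of length $m$ is a family $b=(b_w)$ of $\p_{j+1}$-measurable functions,
indexed by the $w\in F$ of length $m$, that does not depend on the variables of level $j$.
Put
$$\norm{b}^2=\sum_w\norm{b_w}_\infty^2,\qquad W(b)=\sum_wU_w\,b_w\,\Delta_j .$$

\begin{thm}\label{thm:gap}
Let $j$ be large. Fix the variables of all other levels so that $\g_j$ holds. For every
system $b$ of length at most $j^3$,
$$\big(\E\norm{W(b)}^2\big)^{1/2}\le\exp(Cj^{5/2})\norm{b},$$
where the expectation is over level $j$.
\end{thm}

We also need a consequence of Lemma~\ref{lem:cycles}. Call a point {\em free} if its
stabilizer in $F$ is trivial. Recall that commuting nontrivial elements of $F$ have the same
axis in the Cayley tree, and that the stabilizer of a line in this tree is cyclic.

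\begin{cor}\label{cor:free}
Almost surely, every nonempty closed set that is invariant under a non-abelian subgroup
$\Lambda\le F$ contains a free point.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:cycles}, all stabilizers are abelian. Pass to a minimal closed invariant
set $Y$, and suppose that it has no free point. By Baire's theorem, some $z\ne1$ fixes a
nonempty relatively open set $O\subset Y$. Finitely many $\Lambda$-translates of $O$ cover
$Y$. So each point of $Y$ is fixed by one of finitely many conjugates $z_1,\ldots,z_n$ of
$z$. For $w\in\Lambda$, the element $wzw^{-1}$ fixes a point of $Y$, and hence commutes with
some $z_i$. Thus the axis of $z$ has a finite $\Lambda$-orbit. This makes $\Lambda$ virtually
cyclic, a contradiction.
\end{proof}

\subsection{The essential spectrum}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $U(b)$ and $\lambda(b)$ for the two operators. By continuity, it suffices to treat a
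fixed $b\neq0$ with Gaussian rational values. Let $h=b^**b$, supported on words of length at
most $m\ge1$. Let $\sigma=\norm{\lambda(h)}=\norm{\lambda(b)}^2$ and $n=\lfloor j^3/m\rfloor$.

The convolution power $h^{*n}$ has $\ell^2$ norm at most $\sigma^n$. Split it according to word
length, and apply Theorem~\ref{thm:gap} to each part. By Markov's inequality, the
Borel--Cantelli lemma and Lemma~\ref{lem:cycles}, almost surely
$$\norm{U(h)^n\Delta_j}\le\exp(Cj^{5/2})\,\sigma^n\qquad\text{for all large } j .$$
Let $\eta>0$, and let $E$ be the spectral projection of $U(h)$ on $[\sigma+\eta,\infty)$. Then
$$\norm{E\Delta_j}\le\exp(Cj^{5/2})\Big(\frac{\sigma}{\sigma+\eta}\Big)^n,$$
which is summable in $j$. Each $\Pi_j$ has finite rank, and $\Pi_j\to1$ strongly. So $E$ is a norm
limit of operators of finite rank. Hence
$\norm{U(b)}_{\ess}^2=\norm{U(h)}_{\ess}\le\sigma+\eta$.

For the other inequality, let $\xi\in\ell^2(F)$ be finitely supported. Take a small ball $O$
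around a free point. Its images under the finitely many relevant words are disjoint. So, for every
unit vector $g\in L^2(O)$, the vector $\sum_w\xi(w)U_wg$ has norm $\norm{\xi}$, and its image under
$U(b)$ has norm $\norm{\lambda(b)\xi}$. Letting $g$ tend weakly to zero gives
$\norm{U(b)}_{\ess}\ge\norm{\lambda(b)}$.
\end{proof}

\subsection{Expansion of sets}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
There are countably many pairs $u,v$, so fix one. Then $\Lambda=\langle u,v\rangle$ is free of rank
two. Let $S=\{u^{\pm1},v^{\pm1}\}$, let $V_wg=g\circ w^{-1}$, and let $P=\frac14\sum_{w\in S}V_w$.
Suppose that the condition on the Jacobians holds. Then $\norm{V_w-U_w}\le\sqrt{5/4}-1<1/8$ for
$w\in S$. By Theorem~\ref{thm:main}, $\norm{P}_{\ess}\le\sqrt3/2+1/8<1$. Moreover, $\Lambda$ has at
least $3^n$ elements of length $n$ in $S$, and $3\cdot4/5>1$. Therefore
\begin{equation}\label{eq:two}
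1-P\ \text{ is Fredholm},\qquad\text{and}\qquad\sum_{w\in\Lambda}\min J_w=\infty .
\end{equation}

We use the following standard fact. If $\norm{g}\le C\norm{Dg}+\norm{D'g}$ with $D'$ compact, then
$D$ is bounded below on $(\ker D)^\perp$. Apply it to $g\mapsto(V_wg-g)_{w\in S}$. It shows that
\eqref{eq:poincare} holds as soon as all $\Lambda$-invariant functions in $L^2$ are constant. For
$g=\one_A$ with $|A|\le 1/2$, inequality \eqref{eq:poincare} says that $|wA\,\triangle\,A|$ is at least
a constant times $|A|$, for some $w\in S$. Since $|A\setminus wA|\le\frac54|w^{-1}A\setminus A|$,
expansion follows.

So it remains to show that invariant functions are constant. Both this statement and \eqref{eq:two}
are unchanged if we conjugate $u$ and $v$ by an element of $F$. We may therefore assume that $\Lambda$
is the set of words spelled by closed paths at a vertex $o$ of its core graph $\mathcal C$ \cite{St}.
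This is a finite directed graph with edges labelled by $1,\ldots,k$. Distinct non-backtracking paths from
a vertex spell distinct reduced words. It is a subdivision of a theta graph, a figure eight or a barbell.

For a family $g=(g_p)$ of $L^2$ functions indexed by the vertices of $\mathcal C$, let $Dg$ be the list
of differences $V_{f_s}g_p-g_q$, over all edges $p\to q$, where $s$ is the label of the edge. The map
$g\mapsto g_o$ identifies $\ker D$ with the invariant functions. Both $\norm{g}-C'\norm{g_o}$ and
$\norm{(1-P)g_o}$ are at most $C'\norm{Dg}$, for some $C'$. So, by \eqref{eq:two},
\begin{equation}\label{eq:below}
\norm{g}\le C''\norm{Dg}\qquad\text{for } g\perp\ker D,
\end{equation}
where $C''$ may depend on the tuple.

Fix an edge $p_0\to q_0$, and call its label $s$. For a cell $c$ with label $s$, let $O_c$ be the preimage
of its halo under $\beta_s$. Let $I_c\supset\ker D$ be the space of families that satisfy all the equations
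$Dg=0$, except that on edges $p\to q$ labelled $s$ we require $g_q(f_sy)=g_p(y)$ only for $y\notin O_c$. By
\eqref{eq:AB}, the space $I_c$ does not depend on $t_c$.

\begin{claim}\label{clm:const}
Almost surely, for every cell $c$ with label $s$: if $I_c=\ker D$, then $g_{p_0}$ is a.e.\ constant on the
preimage of the core of $c$ under $\beta_s$, for all $g\in I_c$.
\end{claim}

\begin{proof}
Fix all variables except $t_c$. The conclusion does not depend on $t_c$. So it suffices to prove it when the
hypothesis holds for $t_c$ in a set $E$ of positive measure. Let $g\in I_c$, and let $G$ be
$g_{p_0}\circ B^{-1}$, read in the chart of $c$. For $t_c\in E$ we have $G\circ\tau_c^{-1}=g_{q_0}\circ A$. The
right side does not depend on $t_c$. Hence $G(x+t-t')=G(x)$ for a.e.\ $x\in\zeta+B(3\ell_j/2)$, whenever
$t,t'\in E$. By Steinhaus's theorem, $E-E$ is a neighborhood of zero. So $G$ is a.e.\ constant on this ball.
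The claim follows, since $B$ is within $Ca_j$ of $\beta_s$.
\end{proof}

\begin{claim}\label{clm:punct}
Let $y$ be a free point. If $c$ has label $s$ and large enough level, and its core contains $\beta_s(y)$, then
$I_c=\ker D$.
\end{claim}

\begin{proof}
Let $g\in I_c$ be orthogonal to $\ker D$. By \eqref{eq:below}, $\norm{g}^2$ is at most a constant, independent of
$c$, times
\begin{equation}\label{eq:defect}
\sum_{p\to q\text{ labelled }s}\Big(\norm{\one_{O_c}g_p}^2+\norm{\one_{f_s(O_c)}g_q}^2\Big).
\end{equation}
Fix an edge $p\to q$ in this sum. Consider the words $w$ spelled by the non-backtracking paths from $p$ that do not
start along this edge. The sum of $\min J_w$ over these words diverges. Indeed, by \eqref{eq:two} it diverges over the
non-backtracking paths that start with some oriented edge $e$. In each of the three possible graphs, a
non-backtracking path leads from any oriented edge to $e$, and prefixing a fixed path changes $\min J_w$ by a bounded
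factor.

Given $L$, choose a finite set of these words with $\sum\min J_w\ge L$. The orbit of $y$ is a tree. So the paths of
these words from $y$ have distinct endpoints, and none of them crosses the edge from $y$ to $f_s(y)$. Hence, once $O_c$
is small enough, the sets $w(O_c)$ are disjoint, and $g_{p'}\circ w=g_p$ on $O_c$, where $p'$ is the endpoint of $w$ in
$\mathcal C$. This gives $\norm{g}^2\ge L\norm{\one_{O_c}g_p}^2$. The same argument at $q$ and $f_s(y)$ bounds the other
term. For large $L$, this contradicts \eqref{eq:defect} unless $g=0$.
\end{proof}

Now let $g\in\ker D$. Consider the points that have no neighborhood on which $g_{p_0}$ is a.e.\ constant. They form a
closed set, invariant under a conjugate of $\Lambda$. By the two claims it has no free point, so by
Corollary~\ref{cor:free} it is empty. As $M$ is connected, $g_{p_0}$ is constant, and so is $g_o$.
\end{proof}

\section{Excluding pairs of short cycles}\label{sec:cycles}

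This section proves Lemma~\ref{lem:cycles}. The difficulty is that a path may visit one cell many times, and then the
effects of its translation may cancel. We first find a scale at which a few well-chosen steps are visited only once.

A {\em diagram} is a finite connected directed graph with edges labelled by $1,\ldots,k$. Loops and multiple edges are
allowed. Its paths spell strings. It is {\em rich} if two closed paths at one vertex spell non-commuting elements of $F$.
A {\em $\delta$-realization} assigns a point $x_p\in M$ to each vertex so that $\dist(f_s(x_p),x_q)\le\delta$ for every
edge $p\to q$ with label $s$. The {\em source point} of this edge is $x_p$. An edge is {\em $\eta$-isolated} in a set of
edges if no other edge of the set with the same label has its source point within $\eta$ of $x_p$.

Let $\delta_i=\ell_i^{1/2}$. Let $N_i$ be the least number of edges in a rich diagram with a $\delta_i$-realization, or
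$\infty$ if there is none. The sequence $N_i$ is non-decreasing. It suffices to show that almost surely
\begin{equation}\label{eq:N}
N_j>j^4\qquad\text{for all large } j .
\end{equation}
Indeed, suppose that $\g_j$ fails. By Lemma~\ref{lem:local}, two non-commuting words of length at most $10j^3$ move some
point by at most $2\ell_j^{3/4}$, for the actual values of the variables. They give a $\delta_j$-realization of a rich
figure eight with at most $20j^3$ edges.

We use one operation, {\em merging}. Let a diagram with at most $N$ edges have a $\delta$-realization, and let
$\eta\ge\delta$. Let $E\subset E'$ be sets of edges, and suppose that no edge of $E$ is $\eta$-isolated in $E'$. Identify any
two edges of $E'$ that have the same label and source points within $\eta$, together with their sources and their targets.
The number of edges drops by at least $|E|/2$. Identified vertices were within $CN\eta$ of each other. So placing each new
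vertex at one of its preimages gives a $CN\eta$-realization. Paths keep spelling the same strings, so a rich diagram stays rich.

A {\em pattern of level $i$} is a $\delta_{i+1}$-realized diagram with at most $16i^4$ edges, together with an edge $e$, such
that
\begin{enumerate}
\item $e$ is $\delta_i$-isolated in the whole diagram, and
\item after $e$ is deleted, the component of each of its endpoints contains a simple cycle with an edge that is
$\delta_i$-isolated in that cycle.
\end{enumerate}
The next two claims and the Borel--Cantelli lemma give \eqref{eq:N}.

\begin{claim}
If $j$ is large and $N_j\le j^4$, then there is a pattern of some level $i\ge j/2$.
\end{claim}

\begin{proof}
Let $q=\lceil100\log j\rceil$. There is $n\in[3j/4,j]$ with
$$N_n\le1.1\,N_{n-q-1},$$
since otherwise $N_j\ge1.1^{\,j/(5q)}>j^4$. Take a rich $\delta_n$-realized diagram $H$ with $N_n$ edges. Two of its fundamental
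cycles spell non-commuting elements. So, by minimality, $H$ is a subdivision of a theta graph, a figure eight or a barbell. Each
simple cycle belongs to a basis of $\pi_1(H)$, which has rank two, and hence spells a nontrivial element.

One of the at most three arcs of $H$ has at least $N_n/3$ edges. If none of them were $\delta_{n-q}$-isolated in $H$, merging would
give $N_{n-q-1}\le\frac56N_n$, contrary to the choice of $n$. So some edge $e$ is $\delta_{n-q}$-isolated. The graph $H\setminus e$
has one or two components, and each contains a simple cycle. Choose one cycle in each component.

Start with $i=n-1$, so that the diagram is $\delta_{i+1}$-realized. Suppose that a chosen cycle has no edge that is
$\delta_i$-isolated in it. Merge, with $E=E'$ equal to this cycle. The image of the cycle has at most half as many edges. It carries
a closed path spelling a nontrivial element, so it contains a simple cycle that spells a nontrivial element. Make this the chosen
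cycle. The other component, if there is one, is unaffected. The new diagram is $\delta_{i-1}$-realized, so replace $i$ by $i-2$ and
repeat.

The process stops after at most $2\log_2(j^4)$ rounds. At the end, $i\ge n-q+2\ge j/2$. In total, points have moved by at most
$2\delta_{i+1}\le\delta_{n-q}/4$. So $e$ is still $\delta_i$-isolated, and we have a pattern.
\end{proof}

\begin{claim}
For large $i$, a pattern of level $i$ exists with probability at most $2a_i^{1/2}$.
\end{claim}

\begin{proof}
Fix the variables of all other levels. Write $K=K_i$, $a=a_i$ and $\delta=\delta_{i+1}\le a^{100}$. Consider strings of length at most
$100i^4$; there are at most $K$ of them. Suppose that a cell $c$ of level $i$ steers $(w,x)$. By Lemma~\ref{lem:local}, given all
variables except $t_c$, for each $x'\in M$,
\begin{equation}\label{eq:hit}
\Pr\big[\dist(w(x),x')\le K\delta\big]\le(K^3\delta/a)^d .
\end{equation}

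Fix a $\delta$-net in $M$ with at most $C\delta^{-d}$ points. Let $Y$ be the set of net points $x$ for which there is a string $u$ such that
$(u,x)$ is steered by some cell and $\dist(u(x),x)\le K\delta$. By \eqref{eq:hit}, $\E|Y|\le K^Ca^{-d}$. So
$$\Pr\big[\,|Y|>a^{-2d}\,\big]\le a^{1/2}.$$
Let $Y_c\subset Y$ consist of the points for which $u$ can be chosen so that its reference path does not touch $c$. This set does not depend
on $t_c$. Consider the following event:
\begin{quote}
There are a cell $c$, points $x,x'\in Y_c$ and a string $w$, such that $c$ steers $(w,x)$ and $\dist(w(x),x')\le K\delta$.
\end{quote}
For each $c$, condition on all variables except $t_c$, and apply \eqref{eq:hit} when $|Y_c|\le a^{-2d}$. The probability that the event holds
and $|Y|\le a^{-2d}$ is at most
$$C\ell_i^{-d}\cdot a^{-4d}\cdot K\cdot(K^3\delta/a)^d\le a^{1/2}.$$

It remains to see that a pattern implies the event. Let $u,u'$ be the strings spelled by its two cycles, which may coincide. Let $x,x'$ be net
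points within $\delta$ of their base points. Let $w$ be spelled by a path of length at most $32i^4+1$ between the base vertices that uses $e$
exactly once. The actual paths of $u,u',w$ from these net points stay within $K\delta$ of the realization, and the reference paths stay within
$2\ell_i^{3/2}$ of it. The isolation distance $\delta_i=\ell_i^{1/2}$ is much larger than the diameter of a halo. So a cell whose core contains the
reference site of an isolated edge steers the corresponding string. For the edge $e$, this cell $c$ is not touched by $u$ or $u'$. Hence
$x,x'\in Y_c$, and the event holds.
\end{proof}

\section{Restricted spectral gap via decoupling}\label{sec:gap}

Throughout this section $j$ is large, the variables of all other levels are fixed, and $\g_j$ holds. All cells have level $j$. Write $R=j^3$, and
drop the index from $\ell_j,a_j,K_j,\Delta_j$. Let $\Gamma_m$ be the least constant with
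$$\big(\E\norm{W(b)}^2\big)^{1/2}\le\Gamma_m\norm{b}$$
for all systems of length $m$. The Cauchy--Schwarz inequality gives $\Gamma_m\le(2k)^{m/2}$. Theorem~\ref{thm:gap} follows from a recursion, proved in
the sub-sections below.

\begin{prop}\label{prop:rec}
For $0\le n<m\le R$,
$$\Gamma_m\le2^{j^2}\big(\Gamma_{m-n-1}+(2k)^{n/2}\big).$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Take $n=\lceil j^{5/2}\rceil$. After at most $\sqrt j$ applications of the proposition, the length is at most $n$. Hence
$\Gamma_m\le2^{(j^2+1)\sqrt j}(2k)^{n/2}\le\exp(Cj^{5/2})$.
\end{proof}

\subsection{Sparse sets}

Everything in this sub-section holds for all values of the variables of level $j$. Call $Z\subset M$ {\em $\mu$-sparse} if, for every $y\in M$ and
$m\le R$, at most $\mu$ words of length $m$ map $y$ into $Z$. Let $Z_0$ be the set of points that are moved by at most $\ell^{4/5}$ by some nontrivial
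cyclically reduced word of length at most $R$.

\begin{lemma}\label{lem:sparse}
Sets of diameter at most $\ell^{3/4}$ are $5R$-sparse. The set $Z_0$ is $2$-sparse.
\end{lemma}

\begin{proof}
Suppose that $v_0$ maps $y$ into a set of diameter at most $\ell^{3/4}$. For any $v$ that does the same, $vv_0^{-1}$ moves $v_0(y)$ by at most
$\ell^{3/4}$. By $\g_j$, all these elements commute, so they lie in a cyclic group. They have length at most $2R$, so there are at most $4R+1$ of them.

Next suppose that $v(y)\in Z_0$, as witnessed by $z$. Then $v^{-1}zv$ moves $y$ by at most $K\ell^{4/5}\le\ell^{3/4}$. By $\g_j$, all the elements obtained
in this way have the same axis. The axis of $z$ passes through $1$, so this common axis passes through $v^{-1}$. A line in a tree has at most two vertices
at a given distance from $1$.
\end{proof}

We have $\norm{\one_ZU_vg}=\norm{\one_{v^{-1}Z}\,g}$. So, if $Z$ is $\mu$-sparse and $m\le R$,
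\begin{equation}\label{eq:bessel}
\sum_{|v|=m}\norm{\one_ZU_vg}^2\le\mu\norm{g}^2 .
\end{equation}
Let $u$ and $v$ range over words of two fixed lengths, both at most $R$. For numbers $\theta_{u,v}\ge0$, it follows that
\begin{equation}\label{eq:HS}
\Big\|\sum_{u,v}\theta_{u,v}\,U_u\one_ZU_v\Big\|\le\mu\Big(\sum_{u,v}\theta_{u,v}^2\Big)^{1/2}.
\end{equation}
To see this, pair the image of $g$ with $g'$ to get $\int_Z\sum\theta_{u,v}(U_vg)\overline{(U_u^{-1}g')}$. Apply the Cauchy--Schwarz inequality, and then
\eqref{eq:bessel} twice.

\subsection{Reduction to independent terms}

Let $b$ be a system of length $m$. Pick a point $x_Q$ in each piece $Q$ of $\p_{j+1}$. Then $W(b)$ is the sum of the operators $U_wb_w\one_Q\Delta$ over all
pairs $(w,Q)$. By the {\em path of $(w,Q)$} we mean the reference path of $w$ from $x_Q$. Lemma~\ref{lem:local} applies to all $y\in Q$. We make three reductions.

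\medskip
{\bf 1. Removing tangled paths.}
Call $(w,Q)$ {\em tangled} if two steps of its path touch the same cell. Let $y\in Q$. Since $w$ is reduced, the two steps have different sources in the Cayley tree.
So two distinct positions on the actual path of $w$ from $y$ are within $C\ell$ of each other. Write the subword between them in reduced form as $p^{-1}zp$, with $z$
nontrivial and cyclically reduced. The point of the path reached after the subword $p$ is moved by $z$ by at most $CK\ell\le\ell^{4/5}$. So the actual path meets $Z_0$.

The contribution of all tangled pairs to $W(b)g$ is therefore bounded pointwise by
$$\sum_{i=0}^m\ \sum_{w=uv,\ |v|=i}\norm{b_w}_\infty\,U_u\one_{Z_0}U_v|\Delta g| .$$
By \eqref{eq:HS}, its operator norm is at most $2(R+1)\norm{b}$. From now on, assume that $b_w$ vanishes on $Q$ when $(w,Q)$ is tangled.

\medskip
{\bf 2. Marking a step.}
Write $w=u\sigma v$, where $\sigma$ is a letter, $|u|=n$ and $|v|=m-n-1$. For each pair, choose a cell $c(w,Q)$ with the label of $\sigma$, whose core contains the site of
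the step $\sigma$ on the path of $(w,Q)$. This cell steers $(w,x_Q)$, because the pair is not tangled. Split $b$ into at most $C$ systems, according to the letter $\sigma$ and
the color of $c(w,Q)$. At the cost of a factor $C$, we may assume that both are fixed.

\medskip
{\bf 3. Activating cells.}
Among the cells of this label and color, choose a random set $\A$ of {\em active} cells, including each independently with probability $1/R$. Call $(w,Q)$ {\em selected} if
$c(w,Q)$ is active and its path touches no other active cell. Each step touches at most one cell of the given color. So the probability $\pi(w,Q)$ of being selected is at least
$R^{-1}(1-1/R)^{R-1}\ge1/(3R)$.

Let $b^\A_w$ be $b_w/\pi(w,Q)$ on $Q$ if $(w,Q)$ is selected, and zero otherwise. This is a system, and
$$W(b)=\E_\A W(b^\A),\qquad\norm{b^\A}\le3R\norm{b}.$$
By Minkowski's inequality, at the cost of a factor $3R$, we may fix $\A$ and assume that $b$ is supported on selected pairs.

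\medskip
Now write
$$W(b)=\sum_{c\in\A}W_c,$$
where $W_c$ collects the pairs with $c(w,Q)=c$. Let $\E'$ denote expectation over the variables of the active cells only. By Lemma~\ref{lem:local}, the only active variable on which
$W_c$ depends is $t_c$. So, given the inactive variables, the operators $W_c$ are independent.

\subsection{The mean and the fluctuation}

The mean is small because the translations are much longer than the diameter of a piece.

\begin{claim}\label{clm:mean}
$\norm{\E'W(b)}\le\norm{b}$.
\end{claim}

\begin{proof}
Fix a selected pair $(w,Q)$ and a function $g$. Let $h=b_w\one_Q\Delta g$. It has integral zero. On $Q$ we have $w(y)=G(H(y)\pm t_c)$, with $c=c(w,Q)$. Thus $U_wh$ is obtained by
transporting $h$ isometrically to $\R^d$ by $H$, translating by $\pm t_c$, and transporting isometrically to $M$ by $G$. Averaging over $t_c$ replaces the translation by convolution
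with the density $\kappa$ of $t_c$. The result, before the last transport, is
$$\xi\mapsto\int_Qh(y)\,\kappa(\xi-H(y))\,J_H(y)^{1/2}\,dy .$$
The factor multiplying $h(y)$ has Lipschitz constant at most $K^Ca^{-d-1}$, and $Q$ has diameter at most $\ell_{j+1}$. Since $\int h=0$, the displayed function is bounded by
$K^Ca^{-d-1}\ell_{j+1}\norm{h}_1$. Its support has volume less than one. Summing over $Q$, and then over the at most $K$ words, gives
$$\norm{\E'W(b)g}\le K^Ca^{-d-1}\ell_{j+1}\norm{b}\norm{g}\le\norm{b}\norm{g}.\qedhere$$
\end{proof}

For the fluctuation we use the matrix Khintchine inequality, in the form that follows by integrating the tail bound in \cite[Theorem 1.5]{Tr}. If $W_c$ are operators between spaces of
dimension at most $N$, and $\epsilon_c$ are independent random signs, then
$$\E_\epsilon\Big\|\sum_c\epsilon_cW_c\Big\|^2\le C\log(2N)\Big(\Big\|\sum_cW_c^*W_c\Big\|+\Big\|\sum_cW_cW_c^*\Big\|\Big).$$
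Our operators factor through the range of $\Delta$. For given values of the variables, their ranges span a space of dimension at most $|\A|\cdot\mathsf{rank}\,\Delta$. So we may take
$N\le\ell_{j+2}^{-3d}$. Independence and the usual symmetrization give
\begin{equation}\label{eq:khin}
\E\norm{W(b)-\E'W(b)}^2\le C\,2^{(j+2)^2}\,\E\Big(\Big\|\sum_cW_c^*W_c\Big\|+\Big\|\sum_cW_cW_c^*\Big\|\Big).
\end{equation}

\begin{claim}\label{clm:var}
$$\E\Big\|\sum_cW_c^*W_c\Big\|\le5R\,\Gamma_{m-n-1}^2\norm{b}^2
\qquad\text{and}\qquad
\Big\|\sum_cW_cW_c^*\Big\|\le25R^2(2k)^n\norm{b}^2 .$$
\end{claim}

\begin{proof}
Let $u$ range over the words of length $n$ with $u\sigma$ reduced. Define a system $b^u$ of length $m-n-1$ by $b^u_v=b_{u\sigma v}$, with value zero when $u\sigma v$ is not reduced.
Put $Y_u=W(b^u)$. Note that $\sum_u\norm{b^u}^2=\norm{b}^2$.

For an active cell $c$, let $O_c$ be the set of points from which the step $\sigma$ touches $c$. These sets are disjoint and have diameter at most $C\ell$, so they are $5R$-sparse. If
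$c(u\sigma v,Q)=c$, then $v(Q)\subset O_c$ by Lemma~\ref{lem:local}. Hence
$$W_c=\sum_uU_{u\sigma}\one_{O_c}Y_u .$$

By sparseness, each point lies in at most $5R$ of the sets $u\sigma(O_c)$. So
$$\sum_c\norm{W_cg}^2\le5R\sum_c\sum_u\norm{\one_{O_c}Y_ug}^2\le5R\sum_u\norm{Y_u}^2\norm{g}^2 .$$
The first bound follows from the definition of $\Gamma_{m-n-1}$.

For the second, \eqref{eq:HS} and pointwise domination give $\norm{\one_{O_c}Y_u}\le5R\norm{b^u}$. By the Cauchy--Schwarz inequality,
$$\norm{W_c^*g}^2\le\Big(\sum_u\norm{\one_{O_c}Y_u}^2\Big)\Big(\sum_u\norm{\one_{O_c}U_{u\sigma}^{-1}g}^2\Big)
\le25R^2\norm{b}^2\sum_u\norm{\one_{O_c}U_{u\sigma}^{-1}g}^2 .$$
Sum over $c$. The sets $O_c$ are disjoint, and there are at most $(2k)^n$ words $u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rec}]
Combine the three reductions with Claim~\ref{clm:mean}, inequality \eqref{eq:khin} and Claim~\ref{clm:var}:
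$$\Gamma_m\le2(R+1)+CR\Big(1+2^{(j+2)^2/2}R\big(\Gamma_{m-n-1}+(2k)^{n/2}\big)\Big).$$
Since $R=j^3$ and $j$ is large, this is at most $2^{j^2}\big(\Gamma_{m-n-1}+(2k)^{n/2}\big)$.
\end{proof}

\end{document}
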